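\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ran}{Ran}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\dbar}{\bar{\partial}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

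\begin{document}

\title[A Sharp Sobolev Inequality for the Rumin Complex]
{A Sharp Sobolev Inequality for \\ the Rumin Complex on Contact Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We find the best constant and all smooth extremals of the CR invariant Sobolev inequality for the middle operator of the Rumin complex on $S^{2n+1}$, $n\ge3$. It follows that the standard contact forms are the only minimizers of the first positive eigenvalue of this operator among contact forms of given volume. The method also gives the sharp Sobolev inequality for the curl operator on all odd-dimensional round spheres.
\end{abstract}

\maketitle

\subsection*{Introduction}

Let $(M,H)$ be a closed contact manifold of dimension $2n+1$ with a contact form $\theta$ and a compatible almost complex structure $J$, and let $g_\theta=d\theta(-,J-)+\theta^2$. The two halves of the Rumin complex $\calE^\bullet$ \cite{Rumin} are joined by a second-order operator $D\colon\calE^n\to\calE^{n+1}$. Throughout, forms are smooth and have complex coefficients. We define the \emph{helicity} of $\alpha\in\calE^n$ by
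\[
\calH(\alpha):=(\sqrt{-1})^{n^2-1}\int_M D\alpha\wedge\bar\alpha .
\]
This is an indefinite Hermitian form which involves no metric. We write $\calS_\theta$ for the symmetric operator which represents it in $L^2(g_\theta)$. Thus $\calS_\theta$ is the contact counterpart of the curl operator, and $\calS_\theta^2=D^\dagger D$ is the Rumin Laplacian on coexact $n$-forms.

Set
\[
s:=\frac{2n+2}{n+2}.
\]
For fixed $J$, the norm $\|D\alpha\|_{L^s(g_\theta)}$ does not depend on $\theta$. Hence the best constant in
\begin{equation}\label{eq:question}
\calH(\alpha)\le C\,\|D\alpha\|_{L^s}^2
\end{equation}
is a CR invariant. For $n=0$ this is the isoperimetric inequality: $\alpha$ is a closed plane curve, $\calH(\alpha)$ is twice the enclosed area, and $\|D\alpha\|_{L^1}$ is the length. Sobolev inequalities for the Rumin complex were established, without best constants, by Baldi, Franchi and Pansu \cite{BFP}. For functions on the sphere, the sharp inequality is the theorem of Jerison and Lee \cite{JL}; see also Frank and Lieb \cite{FL}. To our knowledge, no sharp inequality was known for Rumin forms of middle degree.

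Let $S^{2n+1}\subset\bC^{n+1}$ be the standard CR sphere and $\theta_0=\sqrt{-1}(\dbar-\partial)|z|^2$. Julg and Kasparov \cite{JK} found the spectrum of $D^\dagger D$ for $\theta_0$, and Kitaoka \cite{Kitaoka} found that of the whole Rumin Laplacian. The first positive eigenvalue of $\calS_{\theta_0}$ is $(n+1)/2$, which is the $L^2$ version of \eqref{eq:question}. We show that the exponent can be lowered from $2$ to the critical value $s$ with no loss. For $\zeta\in\bC^{n+1}$ with $|\zeta|<1$, put
\[
\Omega_\zeta:=(1-z\cdot\bar\zeta)^{-n-2}\,dz_1\wedge\cdots\wedge dz_{n+1}\big|_{S^{2n+1}} .
\]

\begin{theorem}\label{thm:sobolev}
Let $n\ge3$. Every $\alpha\in\calE^n$ on the standard CR sphere $S^{2n+1}$ satisfies
\begin{equation}\label{eq:sobolev}
\calH(\alpha)\le C_n\,\|D\alpha\|_{L^s}^2,
\qquad
C_n:=\frac{(n!)^{1/(n+1)}}{2\pi(n+1)} .
\end{equation}
Equality holds if and only if
$D\alpha=c\,\Omega_\zeta+c'\,\overline{\Omega_\zeta}$
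for some $|\zeta|<1$ and $c,c'\in\bC$, with $c'=0$ when $n$ is even.
If $n\ge4$, then \eqref{eq:sobolev} also holds with $|\calH(\alpha)|$ on the left.
\end{theorem}

By the Cayley transform, \eqref{eq:sobolev} holds for compactly supported forms on the Heisenberg group. The constant is still the best one, because cutting off a smooth form in a Heisenberg ball of radius $\epsilon$ changes $D\alpha$ by $O(\epsilon^n)$ in $L^s$.

The theorem follows from a stronger, pointwise, comparison with a scalar operator. Let $\calY_\theta=\Delta_b+\frac{n}{2n+2}R_\theta$ be the CR Yamabe operator, where $R_\theta$ is the Webster scalar curvature.

\begin{theorem}\label{thm:green}
Let $\theta$ be any positive contact form on the standard CR sphere $S^{2n+1}$. If $n\ge3$, then
\begin{equation}\label{eq:green}
\calH(\alpha)\le\frac{n^2}{2(n+1)}\int_{S^{2n+1}}|D\alpha|\;\calY_\theta^{-1}|D\alpha|\;d\vol_\theta
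\end{equation}
for all $\alpha\in\calE^n$. If $n\ge4$, the same bound holds for $|\calH(\alpha)|$.
For forms of type $(n,0)$, both \eqref{eq:sobolev} and \eqref{eq:green} hold for every $n\ge1$.
\end{theorem}

The spectrum of the Rumin complex has mostly been studied on Sasakian manifolds, where K\"ahler-type identities are available \cite{Kitaoka,Kitaoka2,Henningsen}. A general contact form on the sphere is not Sasakian. Nevertheless the two theorems give sharp spectral information about all such forms.

\begin{corollary}\label{cor:eigen}
Let $n\ge3$, let $\theta$ be a positive contact form on the standard CR sphere $S^{2n+1}$, and let $\lambda_1(\theta)$ be the first positive eigenvalue of $\calS_\theta$. Then
\begin{equation}\label{eq:FK}
\lambda_1(\theta)\,\Vol(\theta)^{1/(n+1)}\ \ge\ \lambda_1(\theta_0)\,\Vol(\theta_0)^{1/(n+1)} ,
\end{equation}
with equality exactly when $\theta$ is a constant multiple of the pullback of $\theta_0$ by a CR automorphism. Moreover, if $\mu_1(\theta)$ is the lowest eigenvalue of $\calY_\theta$, then
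\begin{equation}\label{eq:hijazi}
\lambda_1(\theta)\ \ge\ \frac{2(n+1)}{n^2}\,\mu_1(\theta)\ \ge\ \frac1n\min R_\theta .
\end{equation}
For $n\ge4$, the same statements hold for the square root of the first positive eigenvalue of $D^\dagger D$.
\end{corollary}

The estimate \eqref{eq:hijazi} is an analogue of Hijazi's inequality for the Dirac operator \cite{Hijazi}, and we borrow from him the idea of weighting with a positive solution of a Yamabe-type equation. His Bochner argument does not carry over to the indefinite second-order operator $\calS_\theta$. We use instead the positive subspace of $\calH$. After multiplication by a positive function, it is still complementary to the nonpositive subspace. It is therefore enough to bound $\calH$ from below on such a multiple, and for the right function this is an integration by parts. The reduction is a form of the min--max principle for eigenvalues in a spectral gap; compare \cite{DES}. It takes care of the holomorphic forms, where the extremals lie. The remaining components are estimated, with room to spare, from the formulas of \cite{JK,Kitaoka}.

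The same reduction solves the Riemannian problem.

\begin{theorem}\label{thm:curl}
Let $n\ge1$ and let $\sigma$ be the probability measure on the round unit sphere $S^{2n+1}$. Every $n$-form $\alpha$ satisfies
\[
\left|\int_{S^{2n+1}}d\alpha\wedge\bar\alpha\right|
\le\frac{\Vol(S^{2n+1})}{n+1}\,\|d\alpha\|_{L^{(2n+1)/(n+1)}(\sigma)}^2 ,
\]
and the constant is the best possible.
\end{theorem}

For $n=1$ this problem goes back to Rivi\`ere's study of the $3$-energy of the Hopf map \cite{Riviere}, and related questions were raised by Frank and Loss \cite{FrankLoss}. We understand that G.~Wang and M.~Zhang have recently worked on this Riemannian inequality and may have proved it. We have not been able to consult their work, and we claim no priority for Theorem \ref{thm:curl}.

We do not prove \eqref{eq:sobolev} for general forms when $n=1$ or $2$, nor the bound for $-\calH$ when $n=3$. In these cases Theorem \ref{thm:curl} gives the sharp bound for $|\calH|$ with respect to $\theta_0$, but with the exponent $(2n+1)/(n+1)$ in place of $s$. Indeed $g_{\theta_0}$ is round, and $D\alpha=d\tilde\alpha$ for a form $\tilde\alpha\equiv\alpha$ modulo $\theta_0$. For $n=1$ the stronger inequality \eqref{eq:green} is false; see Remark \ref{rem:three}.

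The paper has four sections.
In \S\ref{sec:rumin}, we diagonalize the helicity on the sphere and recall the inequality of Jerison and Lee.
In \S\ref{subsec:weight}, we prove the reduction described above.
We apply it to the component of type $(n,0)$ in \S\ref{subsec:top}, and we treat the other components in \S\ref{subsec:mixed}.
Theorems \ref{thm:sobolev} and \ref{thm:green} and the corollary are proved in \S\ref{sec:proof}, and Theorem \ref{thm:curl} in \S\ref{sec:curl}.

\section{The Rumin complex in middle degree}\label{sec:rumin}

\subsection{The helicity on contact manifolds}\label{subsec:general}

Intrinsically, $\calE^n$ is the space of $n$-forms modulo $\theta$ and $d\theta$, while $\calE^{n+1}$ is the space of $(n+1)$-forms whose wedge products with $\theta$ and $d\theta$ vanish. Each class $\alpha\in\calE^n$ has a representative $\tilde\alpha$ with $d\tilde\alpha\in\calE^{n+1}$, and $D\alpha=d\tilde\alpha$. Once $\theta$ is chosen, $\calE^n$ is identified with the primitive horizontal $n$-forms, and $\calE^{n+1}=\theta\wedge\calE^n$.

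We orient $M$ by $d\vol_\theta=\theta\wedge(d\theta)^n/n!$ and define $\calS_\theta\colon\calE^n\to\calE^n$ by
\[
(\sqrt{-1})^{n^2-1}D\alpha\wedge\bar\gamma=\langle\calS_\theta\alpha,\gamma\rangle\,d\vol_\theta,
\qquad\gamma\in\calE^n .
\]
It is symmetric by Stokes' theorem. Write $\calE^n=\bigoplus_{j=0}^n\calE^{n-j,j}$ for the decomposition into types, and $\gamma_j$ for the component of $\gamma$ in $\calE^{n-j,j}$. The Hodge--Riemann relations give
\begin{equation}\label{eq:HR}
D\alpha=\theta\wedge\gamma
\quad\Longrightarrow\quad
\calS_\theta\alpha=-\sqrt{-1}\sum_j(-1)^j\gamma_j .
\end{equation}
In particular $|\calS_\theta\alpha|=|D\alpha|$ at each point.

If $\theta$ is replaced by $w\theta$ with $w>0$, then $|D\alpha|$ is multiplied by $w^{-(n+2)/2}$, the volume form is multiplied by $w^{n+1}$, and $\calY_{w\theta}=w^{-(n+2)/2}\calY_\theta\,w^{n/2}$. So both sides of \eqref{eq:sobolev} and \eqref{eq:green} are independent of $\theta$.

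\subsection{The helicity on the CR spheres}\label{subsec:sphere}

From now on we work on $S=S^{2n+1}$ with the contact form $\theta_0$, and we write $\calS=\calS_{\theta_0}$. The total volume is
\[
V=(4\pi)^{n+1}/n! .
\]
The inner product $(\,,)$ and the norms $\|\ \|$ and $\|\ \|_s$ are taken with respect to the probability measure $\sigma=d\vol_{\theta_0}/V$. Thus $\calH(\alpha)=V(\calS\alpha,\alpha)$.

Let $\calV_{m,l}$ be the space of spherical harmonics of degree $m$ in $z$ and $l$ in $\bar z$. By \cite{Folland},
\begin{equation}\label{eq:scalar}
\partial_b^\dagger\partial_b=\tfrac12m(l+n),
\qquad
\dbar_b^\dagger\dbar_b=\tfrac12l(m+n)
\qquad\text{on }\calV_{m,l}.
\end{equation}
As in \cite{Kitaoka}, $\Psi^{(a,b)}_{(q,j,i,p)}$ denotes the $U(n+1)$-irreducible subspace of primitive $(a,b)$-forms with highest weight
\[
(q,\underbrace{1,\dots,1}_{j},0,\dots,0,\underbrace{-1,\dots,-1}_{i},-p).
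\]

\begin{proposition}[\cite{JK}, {\cite[\S1.2 and \S2.3]{Kitaoka}}]\label{prop:decomp}
The space $\calE^n$ is the orthogonal sum of $\Ker\calS$ and the following irreducible eigenspaces of $\calS$.

\smallskip\noindent
Case $\mathrm{I}$: For $p\ge1$, the space $\Psi^{(n,0)}_{(-1,0,n-1,p)}$, with eigenvalue $(p+n)/2$.

\smallskip\noindent
Case $\mathrm{II}$: For $i+j=n-1$ and $p,q\ge1$, define $A,B>0$ by
\[
A^2=\tfrac12(p+i)(q+j+1),\qquad B^2=\tfrac12(q+j)(p+i+1).
\]
The maps $\psi\mapsto\psi'=\partial_b\psi/A$ and $\psi\mapsto\psi''=\dbar_b\psi/B$ are isometries from $\Psi^{(i,j)}_{(q,j,i,p)}$ onto $\Psi^{(i+1,j)}_{(q,j,i,p)}$ and $\Psi^{(i,j+1)}_{(q,j,i,p)}$. The eigenspace consists of the forms $B\psi'-A\psi''$, and the eigenvalue is $(-1)^{j+1}(A^2+B^2)$.

\smallskip\noindent
Case $\mathrm{III}$: For $q\ge1$, the space $\Psi^{(0,n)}_{(q,n-1,0,-1)}$, with eigenvalue $(-1)^{n+1}(q+n)/2$.
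\end{proposition}

\begin{proof}
The decomposition and the values of $A$ and $B$ are in the references. We check the signs, which do not appear in the spectrum of $D^\dagger D$. With $T$ the Reeb vector field,
\[
D=\theta_0\wedge\bigl(\mathcal L_T-\sqrt{-1}(\partial_b+\dbar_b)(\partial_b^\dagger-\dbar_b^\dagger)\bigr),
\]
and $-\sqrt{-1}\mathcal L_T=(p+i-q-j)/2$ on $\Psi^{(a,b)}_{(q,j,i,p)}$. In Cases I and III, $\partial_b^\dagger$ and $\dbar_b^\dagger$ vanish, and \eqref{eq:HR} gives the eigenvalue. In Case II we have $-\sqrt{-1}\mathcal L_T=A^2-B^2$, and $\partial_b^\dagger-\dbar_b^\dagger$ sends $\psi'$ to $A\psi$ and $\psi''$ to $-B\psi$. Hence \eqref{eq:HR} gives
\[
\calS\psi'=(-1)^{j+1}B\,(B\psi'-A\psi''),\qquad
\calS\psi''=(-1)^{j}A\,(B\psi'-A\psi'').
\]
The other irreducible summands of the spaces $\calE^{n-j,j}$ consist of exact forms, so they lie in $\Ker\calS$.
\end{proof}

Fix $\alpha\in\calE^n$ and put $\beta=\calS\alpha$. Let $t_0$ and $t_{n+1}$ be the absolute values of the contributions of Cases I and III to $(\calS\alpha,\alpha)$. For $1\le r\le n$, let $t_r$ be that of Case II with $j=r-1$. Then
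\begin{equation}\label{eq:alternating}
(\calS\alpha,\alpha)=\sum_{r=0}^{n+1}(-1)^r\,t_r,\qquad t_r\ge0 .
\end{equation}
If $B\psi_{p,q}'-A\psi_{p,q}''$ are the components of $\beta$ in Case II for a given $j$, then
\begin{equation}\label{eq:tr}
t_{j+1}=\sum_{p,q\ge1}\|\psi_{p,q}\|^2 .
\end{equation}
Complex conjugation of $\alpha$ exchanges $t_r$ with $t_{n+1-r}$, and $|\beta_j|$ with $|\beta_{n-j}|$.

\subsection{The CR Yamabe operator}

Let
\[
Y:=\frac4{n^2}\calY_{\theta_0}=1+\frac4{n^2}\Delta_b,
\qquad
\calG(f):=(Y^{-1}f,f).
\]
The kernel of $Y^{-1}$ is a positive multiple of $|1-z\cdot\bar z'|^{-n}$ (see \cite{FL}). The theorem of Jerison and Lee \cite{JL} states that
$\|\varphi\|_{2+2/n}^2\le(Y\varphi,\varphi)$,
with equality exactly for the multiples of $|1-z\cdot\bar\zeta|^{-n}$, $|\zeta|<1$. We use the dual form \cite{FL}:
\begin{equation}\label{eq:JL}
\calG(f)\le\|f\|_s^2 .
\end{equation}
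Equality holds exactly when $f$ is a multiple of $|1-z\cdot\bar\zeta|^{-n-2}$, and then $Y^{-1}f$ is a multiple of $|1-z\cdot\bar\zeta|^{-n}$.

\section{Estimates for the components of the helicity}\label{sec:estimates}

\subsection{Weighted positive subspaces}\label{subsec:weight}

Consider a homogeneous Hermitian vector bundle over a homogeneous space of a compact Lie group $G$. Let $P$ be a symmetric $G$-invariant differential operator on its sections. It preserves the isotypic components, which have finite dimension. Let $\Pi$ be the orthogonal projection onto the closed span of the eigenspaces of $P$ with positive eigenvalue.

\begin{lemma}\label{lem:weight}
Let $v$ and $W$ be smooth positive functions such that
\begin{equation}\label{eq:hyp}
(P(vh),vh)\ge\int W\,|vh|^2\,d\sigma
\qquad\text{for all smooth }h\in\Ran\Pi .
\end{equation}
Then every smooth section $u$ satisfies
\[
(Pu,u)\le\int W^{-1}|Pu|^2\,d\sigma .
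\]
If equality holds, then $Pu=Wvh$ for some smooth $h\in\Ran\Pi$.
\end{lemma}

\begin{proof}
The operator $\Pi v$ on $\Ran\Pi$ is bounded, self-adjoint and at least $\min v$. So there is $h\in\Ran\Pi$ with $\Pi(vh)=\Pi u$. For $g\in G$ we have $g\cdot h=(\Pi(g\cdot v))^{-1}\Pi(g\cdot u)$, which is a smooth $L^2$-valued function of $g$. Hence $h$ is smooth.

Put $w=vh$. Since $u-w\in\Ker\Pi$, we have $(P(u-w),u-w)\le0$. Together with \eqref{eq:hyp}, this gives
\begin{align*}
(Pu,u)&\le2\Re(Pu,w)-\int W|w|^2\,d\sigma\\
&=\int W^{-1}\bigl(|Pu|^2-|Pu-Ww|^2\bigr)\,d\sigma .\qedhere
\end{align*}
\end{proof}

\subsection{The component of type $(n,0)$}\label{subsec:top}

We apply Lemma \ref{lem:weight} to the scalar operator
\[
P:=1+\frac2n\Bigl(\frac1{n+1}\,\partial_b^\dagger\partial_b-\dbar_b^\dagger\dbar_b\Bigr).
\]
By \eqref{eq:scalar},
\begin{equation}\label{eq:Pspec}
P=\Bigl(1+\frac m{n+1}\Bigr)(1-l)\qquad\text{on }\calV_{m,l}.
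\end{equation}
So $\Pi$ is the Szeg\H{o} projection, and the smooth elements of $\Ran\Pi$ are the CR functions.

\begin{lemma}\label{lem:identity}
Let $\varphi$ be a smooth positive function, let $h$ be a smooth CR function, and put $w=\varphi^{-2/n}h$ and $\xi=\partial_b\log\varphi$. Then
\[
(Pw,w)=\int\frac{Y\varphi}{\varphi}\,|w|^2\,d\sigma
+\frac{2}{n(n+1)}\Bigl\|\partial_bw-\frac{2(n+1)}{n}\,w\,\xi\Bigr\|^2 .
\]
\end{lemma}

\begin{proof}
We have $\dbar_bw=-\frac2nw\bar\xi$, and therefore $\partial_b|w|^2=\bar w\,\partial_bw-\frac2n|w|^2\xi$. It follows that
\[
\bigl\langle d_b(|w|^2/\varphi),d_b\varphi\bigr\rangle
=2\Re\langle\partial_bw,w\xi\rangle-\frac{2(n+2)}n|w\xi|^2 .
\]
Since $|\dbar_bw|^2=\frac4{n^2}|w\xi|^2$, expanding the square gives the pointwise identity
\[
\frac{|\partial_bw|^2}{n+1}-|\dbar_bw|^2
=\frac1{n+1}\Bigl|\partial_bw-\frac{2(n+1)}nw\xi\Bigr|^2
+\frac2n\bigl\langle d_b(|w|^2/\varphi),d_b\varphi\bigr\rangle .
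\]
Multiply by $2/n$, add $|w|^2$, and integrate the last term by parts.
\end{proof}

\begin{proposition}\label{prop:scalar}
Let $n\ge1$. Every smooth function $u$ satisfies
\[
(Pu,u)\le\calG(|Pu|).
\]
If equality holds and $|Pu|$ is a multiple of $|1-z\cdot\bar\zeta|^{-n-2}$, then $Pu$ is a multiple of $(1-z\cdot\bar\zeta)^{-n-2}$.
\end{proposition}

\begin{proof}
Let $f$ be a smooth positive function with $f\ge|Pu|$. Then $\varphi=Y^{-1}f$ is smooth and positive. By Lemma \ref{lem:identity}, the hypothesis \eqref{eq:hyp} holds with $v=\varphi^{-2/n}$ and $W=f/\varphi$. Lemma \ref{lem:weight} gives
\[
(Pu,u)\le\int\frac\varphi f\,|Pu|^2\,d\sigma\le\int\varphi f\,d\sigma=\calG(f).
\]
Now take $f=(|Pu|^2+\epsilon)^{1/2}$ and let $\epsilon\to0$.

For the second assertion we may assume $Pu\ne0$ and take $f=|Pu|$. Then $\varphi$ is a multiple of $|1-z\cdot\bar\zeta|^{-n}$, so $Wv=f\varphi^{-1-2/n}$ is constant. By the equality case of Lemma \ref{lem:weight}, $Pu$ is a CR function. Hence $F=(1-z\cdot\bar\zeta)^{n+2}Pu$ is a CR function of constant modulus. Its conjugate is a multiple of $1/F$ and is also CR, so $F$ is constant.
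\end{proof}

\begin{remark}
Let $b=\sum b_m$, $b_m\in\calV_{m,0}$, be a holomorphic polynomial, and take $u\in\Ran\Pi$ with $Pu=b$. Then $(Pu,u)=\sum\frac{n+1}{m+n+1}\|b_m\|^2$ is the mean of $|b|^2$ over the unit ball. By \eqref{eq:JL} it is at most $\|b\|_s^2$. This is the analogue in $\bC^{n+1}$ of Carleman's sharp inequality in the disc \cite{Carleman}. The case of $\bC^2$ was studied by Barrett and Hammond in connection with Fefferman's measure.
\end{remark}

\begin{proposition}\label{prop:top}
Let $n\ge1$. In the notation of \eqref{eq:alternating},
\[
t_0-t_1\le\frac2{n+1}\,\calG(|\beta_0|),
\qquad
t_{n+1}-t_n\le\frac2{n+1}\,\calG(|\beta_n|).
\]
\end{proposition}

\begin{proof}
The $(n,0)$-form $\Int_T(dz_1\wedge\cdots\wedge dz_{n+1})$ has constant length. Let $\varpi$ be its normalization to length $1$. Multiplication by $\varpi$ shifts highest weights by $(-1,\dots,-1)$, so
\[
\calV_{m,l}\cdot\varpi=\Psi^{(n,0)}_{(l-1,0,n-1,m+1)} .
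\]
Write $\beta_0=b\,\varpi$ and $b=\sum b_{m,l}$. We apply Proposition \ref{prop:decomp} with $p=m+1$ and $q=l-1$. The terms with $l=0$ belong to Case I, with eigenvalue $(m+n+1)/2$. The terms with $l=1$ vanish. The terms with $l\ge2$ are the forms $B\psi'_{p,q}$ of Case II with $j=0$, where $B^2=(l-1)(m+n+1)/2$. By \eqref{eq:tr},
\begin{equation}\label{eq:t0t1}
t_0=\sum_m\frac{2\|b_{m,0}\|^2}{m+n+1},
\qquad
t_1=\sum_{m}\sum_{l\ge2}\frac{2\|b_{m,l}\|^2}{(m+n+1)(l-1)} .
\end{equation}
By \eqref{eq:Pspec} there is a smooth function $u$ with $Pu=b$, and $t_0-t_1=\frac2{n+1}(Pu,u)$. So the first inequality is Proposition \ref{prop:scalar}. The second is its complex conjugate.
\end{proof}

\subsection{The components of mixed type}\label{subsec:mixed}

Put $\nu=n/2$. Let $\nabla$ be the horizontal part of the canonical connection of $S=U(n+1)/U(n)$, acting on $\calE^{a,b}$, and let
\[
Y_\nabla:=1+\nu^{-2}\,\nabla^\dagger\nabla .
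\]
The connection is unitary, so $|d_b|\eta||\le|\nabla\eta|$ almost everywhere. Taking $\eta=Y_\nabla^{-1}\gamma$, we obtain
\begin{equation}\label{eq:kato}
\begin{aligned}
(Y_\nabla^{-1}\gamma,\gamma)
&=2\Re(\gamma,\eta)-\|\eta\|^2-\nu^{-2}\|\nabla\eta\|^2\\
&\le2(|\gamma|,|\eta|)-\|\eta\|^2-\nu^{-2}\bigl\|d_b|\eta|\bigr\|^2
\le\calG(|\gamma|).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:casimir}
In Case $\mathrm{II}$, $Y_\nabla\psi'=y'\psi'$ and $Y_\nabla\psi''=y''\psi''$, where
\begin{align*}
\nu^2y'&=(p+\nu-1)(q+\nu+1)-j,\\
\nu^2y''&=(p+\nu+1)(q+\nu-1)-i .
\end{align*}
\end{lemma}

\begin{proof}
The horizontal space corresponds to the orthogonal complement of $\mathfrak u(1)\oplus\mathfrak u(n)$ in $\mathfrak u(n+1)$. Hence $2\nabla^\dagger\nabla$ is the Casimir operator of $U(n+1)$ minus those of $U(n)$ and $U(1)$; the factor $2$ is fixed by \eqref{eq:scalar}. On $\Psi^{(a,b)}_{(q,j,i,p)}$ with $p,q\ge1$, the three Casimir operators have the eigenvalues
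\begin{gather*}
p(p+n)+q(q+n)+i(n-i)+j(n-j),\\
a(n+1-a)+b(n+1-b),
\qquad
\bigl((p+i-q-j)-(a-b)\bigr)^2 .
\end{gather*}
For the last one, note that the generator of $U(1)$ is the difference of the generators of the centers of $U(n+1)$ and $U(n)$. When $(a,b)=(i+1,j)$ and $i+j=n-1$, we get
\[
2\nabla^\dagger\nabla=p(p+n)+q(q+n)-(2j+1)-(p-q-1)^2 ,
\]
which is the formula for $y'$. Exchanging $(p,i)$ and $(q,j)$ gives $y''$.
\end{proof}

The next lemma is the only place where the dimension is restricted.

\begin{lemma}\label{lem:numbers}
Suppose that $n\ge4$, or that $n=3$ and $i=j=1$. Then, in Case $\mathrm{II}$,
\[
\frac{B^2}{y'}+\frac{A^2}{y''}>\frac{n+1}2 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:casimir} it is enough to prove $\nu^2(F'+F'')>2\nu+1$, where
\[
F'=\frac{(p+i+1)(q+j)}{(p+\nu-1)(q+\nu+1)},
\qquad
F''=\frac{(p+i)(q+j+1)}{(p+\nu+1)(q+\nu-1)} .
\]
By symmetry we may assume $i\ge j$. For $\nu\ge2$ and $q\ge1$, monotonicity in $q$ gives
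\begin{equation}\label{eq:mono}
\frac{q}{q+\nu+1}\ge\frac1{\nu+2},\qquad
\frac{q+1}{q+\nu-1}\ge\frac2\nu,\qquad
\frac{q+2}{q+\nu+1}\ge\frac3{\nu+2}.
\end{equation}

\smallskip\noindent
{\bf Case 1:} $j=0$ and $n\ge4$.

Here $i=2\nu-1\ge\nu+1$, so the factor depending on $p$ is greater than $1$ in $F'$ and at least $1$ in $F''$. By \eqref{eq:mono},
\[
\nu^2(F'+F'')>\frac{\nu^2}{\nu+2}+2\nu\ge2\nu+1 .
\]

\smallskip\noindent
{\bf Case 2:} $j\ge1$.

We have $F'F''=\Phi_i(p)\,\Phi_j(q)$, where
\[
\Phi_i(p)=\frac{(p+i)(p+i+1)}{(p+\nu-1)(p+\nu+1)}=\frac{(p+i+\frac12)^2-\frac14}{(p+\nu)^2-1}.
\]
Since $i+\frac12\ge\nu$, we have $\Phi_i(p)>1$. If $n=3$, then also $\Phi_j(q)>1$, and $\nu^2(F'+F'')>2\nu^2=\frac92>4$. If $n\ge4$, then \eqref{eq:mono} gives
\[
\Phi_j(q)\ge\Phi_1(q)\ge\frac6{\nu(\nu+2)}\ge\frac3{\nu^2}.
\]
Hence $\nu^2(F'+F'')\ge2\nu^2\sqrt{F'F''}>2\sqrt3\,\nu>2\nu+1$.
\end{proof}

\begin{proposition}\label{prop:mixed}
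Suppose that $n\ge4$ and $1\le r\le n$, or that $n=3$ and $r=2$. Then
\[
t_r\le\frac2{n+1}\bigl(\calG(|\beta_{r-1}|)+\calG(|\beta_r|)\bigr),
\]
with equality only if $\beta_{r-1}=\beta_r=0$.
\end{proposition}

\begin{proof}
Let $j=r-1$ and $i=n-r$. The component of $\beta_j$ in $\Psi^{(i+1,j)}_{(q,j,i,p)}$ is $B\psi'_{p,q}$, and that of $\beta_{j+1}$ in $\Psi^{(i,j+1)}_{(q,j,i,p)}$ is $-A\psi''_{p,q}$. The operator $Y_\nabla^{-1}$ is positive and invariant, so discarding the other irreducible components in \eqref{eq:kato} gives
\[
\calG(|\beta_j|)+\calG(|\beta_{j+1}|)\ge\sum_{p,q\ge1}\Bigl(\frac{B^2}{y'}+\frac{A^2}{y''}\Bigr)\|\psi_{p,q}\|^2 .
\]
By Lemma \ref{lem:numbers} and \eqref{eq:tr}, the right-hand side is at least $\frac{n+1}2t_r$, and it is strictly larger if $t_r>0$. If $t_r=0$, equality requires $\calG(|\beta_j|)=\calG(|\beta_{j+1}|)=0$.
\end{proof}

\section{Proof of Theorems \ref{thm:sobolev} and \ref{thm:green}}\label{sec:proof}

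By \S\ref{subsec:general} we may take $\theta=\theta_0$. We group the terms of \eqref{eq:alternating} according to the parity of $n$.

\medskip\noindent
{\bf Case 1:} $n$ is even and $n\ge4$.

Discarding $-t_3,-t_5,\dots,-t_{n+1}$, we have
\[
(\calS\alpha,\alpha)\le(t_0-t_1)+t_2+t_4+\cdots+t_n .
\]

\medskip\noindent
{\bf Case 2:} $n$ is odd and $n\ge3$.

Now $t_1$ and $t_n$ are distinct terms with negative sign, and we keep both:
\[
(\calS\alpha,\alpha)\le(t_0-t_1)+\sum_{\substack{2\le r\le n-1\\ r\text{ even}}}t_r+(t_{n+1}-t_n).
\]

\medskip
In both cases we apply Proposition \ref{prop:top} to the terms in parentheses and Proposition \ref{prop:mixed} to the others. Each of $\beta_0,\dots,\beta_n$ is used exactly once. This gives the first inequality in
\begin{equation}\label{eq:chain}
\frac{n+1}2\,(\calS\alpha,\alpha)\le\sum_{j=0}^n\calG(|\beta_j|)\le\calG(|\beta|)\le\|\beta\|_s^2 .
\end{equation}
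The second holds because the kernel of $Y^{-1}$ is positive and
\begin{equation}\label{eq:CS}
\sum_j|\beta_j(z)|\,|\beta_j(z')|\le|\beta(z)|\,|\beta(z')| .
\end{equation}
The third is \eqref{eq:JL}. Since $|\beta|=|D\alpha|$ and $Y^{-1}=\frac{n^2}4\calY_{\theta_0}^{-1}$, we obtain \eqref{eq:green}. Since
\[
\frac2{n+1}V^{1-2/s}=\frac2{n+1}V^{-1/(n+1)}=C_n ,
\]
we also obtain \eqref{eq:sobolev}.

We next bound $-\calH$ for $n\ge4$. If $n$ is even, then $\calH(\bar\alpha)=-\calH(\alpha)$ and there is nothing to prove. If $n$ is odd, then
\[
-(\calS\alpha,\alpha)\le t_1+t_3+\cdots+t_n .
\]
So Proposition \ref{prop:mixed} gives \eqref{eq:chain} for $-\calS$, with strict inequality unless $\beta=0$.

If $\alpha$ has type $(n,0)$, then $t_r=0$ for $r\ge2$. In this case \eqref{eq:chain} follows from Proposition \ref{prop:top} alone, for every $n\ge1$. This completes the proof of Theorem \ref{thm:green}.

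It remains to find the extremals. Suppose that $\beta\ne0$ and that equality holds throughout \eqref{eq:chain}. By the equality case of \eqref{eq:JL}, $|\beta|$ is a positive multiple of $|1-z\cdot\bar\zeta|^{-n-2}$ for some $\zeta$. Equality in \eqref{eq:CS} shows that each $|\beta_j|$ is a constant multiple of $|\beta|$. By Proposition \ref{prop:mixed}, all components vanish except $\beta_0$ and, when $n$ is odd, $\beta_n$. Finally, equality holds in Proposition \ref{prop:top} for these components. By Proposition \ref{prop:scalar}, $\beta_0$ and $\overline{\beta_n}$ are multiples of $(1-z\cdot\bar\zeta)^{-n-2}\varpi$. Since $\theta_0\wedge\varpi$ is a multiple of $\Omega_0$, formula \eqref{eq:HR} shows that $D\alpha$ has the stated form.

Conversely, let $\alpha=c\,\varpi+c'\bar\varpi$, with $c'=0$ if $n$ is even. By Cases I and III of Proposition \ref{prop:decomp}, $\calS\alpha=\frac{n+1}2\alpha$. As $|\alpha|$ is constant, equality holds in \eqref{eq:sobolev}. This settles $\zeta=0$, because $\calH(\alpha)$ depends only on $D\alpha$. For general $\zeta$, the form $\Omega_\zeta$ is a multiple of the pullback of $\Omega_0$ by an automorphism of the ball, and both sides of \eqref{eq:sobolev} are CR invariant. Theorem \ref{thm:sobolev} is proved.

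\begin{proof}[Proof of Corollary \ref{cor:eigen}]
In this proof, norms are those of $g_\theta$. Let $\calS_\theta\alpha=\lambda\alpha$ with $\lambda>0$ and $\|\alpha\|_{L^2}=1$. The form $\alpha$ is coexact, so it is smooth by the hypoellipticity of the Rumin Laplacian \cite{Rumin}. We have $\calH(\alpha)=\lambda$ and $|D\alpha|=\lambda|\alpha|$. By \eqref{eq:sobolev} and H\"older's inequality,
\[
\lambda\le C_n\lambda^2\|\alpha\|_{L^s}^2\le C_n\lambda^2\Vol(\theta)^{1/(n+1)} .
\]
This is \eqref{eq:FK}. If equality holds, then $\alpha$ is an extremal and $|D\alpha|$ is constant for $g_\theta$. By \S\ref{subsec:general}, $\theta$ is then a constant multiple of $|1-z\cdot\bar\zeta|^{-2}\theta_0$. These forms are the multiples of the pullbacks of $\theta_0$, and they do give equality.

In the same way, \eqref{eq:green} gives $\lambda\le\frac{n^2}{2(n+1)}\lambda^2/\mu_1(\theta)$, and $\mu_1(\theta)\ge\frac n{2n+2}\min R_\theta$. This proves \eqref{eq:hijazi}.

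For $n\ge4$ the argument applies to $|\lambda|$ when $\lambda<0$, and the eigenvalues of $D^\dagger D$ are the numbers $\lambda^2$. No new case of equality arises: for even $n$ the spectrum of $\calS_\theta$ is symmetric, and for odd $n$ the bound for $-\calH$ is strict.
\end{proof}

\begin{remark}\label{rem:three}
For $n=1$ the terms $t_1$ and $t_n$ coincide, and \eqref{eq:green} fails. To see this, take $\alpha$ real and write $\beta_0=b\,\varpi$. Then $t_2=t_0$ and $|\beta|^2=2|b|^2$, so \eqref{eq:green} reads $t_0-\frac12t_1\le\calG(|b|)$. The eigenspace of Case II with $p=q=1$ contains a nonzero real form, whose $(1,0)$-part is $\bar F\varpi$ with $F\in\calV_{2,0}$. Normalize $\|F\|=1$. We can therefore choose $\alpha$ so that $b=1+\epsilon F+\frac\epsilon3\bar F$. By \eqref{eq:t0t1},
\[
t_0-\tfrac12t_1=1+\tfrac49\epsilon^2 .
\]
On the other hand $|b|=1+\frac43\epsilon\Re F+\frac29\epsilon^2(\Im F)^2+O(\epsilon^3)$ and $YF=5F$, so $\calG(|b|)=1+\frac25\epsilon^2+O(\epsilon^3)$, which is smaller. This example does not contradict \eqref{eq:sobolev}.
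\end{remark}

\section{Proof of Theorem \ref{thm:curl}}\label{sec:curl}

In this section $S$ is the round unit sphere in $\bR^{2n+2}$, $\rho$ is the distance to the origin, and $X=\rho\,\partial_\rho$. Define the symmetric operator $\curl$ on $n$-forms by
\[
(\sqrt{-1})^{n^2-1}d\alpha\wedge\bar\gamma=\langle\curl\alpha,\gamma\rangle\,d\vol ,
\]
and let $P=\curl/(n+1)$. We verify the hypothesis of Lemma \ref{lem:weight} for this operator. Closed self-dual forms on the ball take the place of holomorphic functions.

Let $\star$ be the constant multiple of the Hodge star on $(n+1)$-forms of $\bR^{2n+2}$ for which $\curl(\eta|_S)=(\Int_X\star\,d\eta)|_S$ for all $n$-forms $\eta$. It is a unitary involution. We use three known facts.

\begin{itemize}
\item[(a)] The coexact $n$-forms on $S$ are spanned in $L^2$ by the forms $(\Int_X\omega)|_S$, where $\omega$ is a closed and coclosed $(n+1)$-form whose coefficients are homogeneous polynomials \cite{IT}.
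\item[(b)] If $\omega$ is a closed and coclosed $(n+1)$-form on a domain in $\bR^{2n+2}$, then $|\omega|^{n/(n+1)}$ is subharmonic \cite{SW}. This is the refined Kato inequality $|d|\omega||^2\le\frac{n+1}{n+2}|\nabla\omega|^2$; see also \cite{CGH}.
\item[(c)] If $\varphi$ is smooth and positive on the closed unit ball and harmonic inside, then
$\|\varphi\|_{(2n+1)/n}^2\le\int_S\varphi\,(\varphi+\frac1n\partial_\rho\varphi)\,d\sigma$, where the norm is taken on $S$ \cite{Escobar,Beckner}.
\end{itemize}

In (a) we may assume $\star\,\omega=\pm\omega$. If the coefficients have degree $m$, then $d\Int_X\omega=(m+n+1)\omega$, so $(\Int_X\omega)|_S$ is an eigenform of $\curl$ with eigenvalue $\pm(m+n+1)$.

Let $h\in\Ran\Pi$ be smooth and nonzero. Let $\omega$ be the coefficientwise harmonic extension to the ball of $d\rho\wedge h+\star(d\rho\wedge h)$. It is smooth up to the boundary. Expanding $h$ in eigenforms shows that $\star\,\omega=\omega$ and $d\omega=0$, and that on $S$
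\[
h=\Int_X\omega,\qquad\curl h=\Int_X(\partial_\rho+n+1)\omega .
\]
For self-dual forms we have $\langle\omega,\omega'\rangle=2\langle\Int_X\omega,\Int_X\omega'\rangle$ on $S$. Hence $|\omega|^2=2|h|^2$ and
\begin{equation}\label{eq:Ph}
\Re\langle Ph,h\rangle=|h|^2+\frac{\partial_\rho|\omega|^2}{4(n+1)} .
\end{equation}

Let $f$ be a smooth positive function on $S$, and let $\varphi$ be the harmonic function on the ball with $\varphi+\frac1n\partial_\rho\varphi=f$ on $S$. At a boundary minimum $\partial_\rho\varphi\le0$, so $\varphi>0$. Put
\[
v=\varphi^{-1/n},\qquad W=f/\varphi,\qquad F=|\omega|^2\varphi^{-2-2/n}.
\]
Since $P$ is symmetric and of first order, $[P,v]$ is a skew-Hermitian endomorphism. So $(P(vh),vh)=\int v^2\Re\langle Ph,h\rangle\,d\sigma$, and \eqref{eq:Ph} gives
\begin{equation}\label{eq:flux}
(P(vh),vh)-\int W|vh|^2\,d\sigma=\frac1{4(n+1)}\int_S\varphi^2\,\partial_\rho F\,d\sigma .
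\end{equation}
Let $U=|\omega|^{n/(n+1)}/\varphi$. Where $\omega\ne0$, fact (b) gives
\[
\Div(\varphi^2\nabla U)=\varphi\,\Div\nabla|\omega|^{n/(n+1)}\ge0 .
\]
Since $F=U^{2+2/n}$ is an increasing convex function of $U$, we have $\Div(\varphi^2\nabla F)\ge0$ on the same set. This set is dense and $F$ is smooth, so the inequality holds on the whole ball. By the divergence theorem, \eqref{eq:flux} is nonnegative. This is \eqref{eq:hyp}.

Now let $\alpha$ be an $n$-form and take $f=(|P\alpha|^2+\epsilon)^{1/2}$. Lemma \ref{lem:weight} gives $(P\alpha,\alpha)\le\int\varphi f\,d\sigma$. By H\"older's inequality and (c),
\[
\int\varphi f\,d\sigma\le\|f\|_{(2n+1)/(n+1)}^2 .
\]
Letting $\epsilon\to0$, we conclude that
\[
(\curl\alpha,\alpha)\le\frac1{n+1}\,\|d\alpha\|_{(2n+1)/(n+1)}^2 .
\]
A reflection changes the sign of the left-hand side and preserves the right-hand side, so the bound holds for the absolute value. Finally, if $\omega$ is constant and self-dual, then $\alpha=(\Int_X\omega)|_S$ has constant length and $\curl\alpha=(n+1)\alpha$. This form gives equality, and the proof is complete.

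\begin{thebibliography}{99}

\bibitem{BFP} A.~Baldi, B.~Franchi and P.~Pansu, \emph{Poincar\'e and Sobolev inequalities for differential forms in Heisenberg groups and contact manifolds}, J. Inst. Math. Jussieu \textbf{21} (2022), 869--920.

\bibitem{Beckner} W.~Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. \textbf{138} (1993), 213--242.

\bibitem{CGH} D.~M.~J.~Calderbank, P.~Gauduchon and M.~Herzlich, \emph{Refined Kato inequalities and conformal weights in Riemannian geometry}, J. Funct. Anal. \textbf{173} (2000), 214--255.

\bibitem{Carleman} T.~Carleman, \emph{Zur Theorie der Minimalfl\"achen}, Math. Z. \textbf{9} (1921), 154--160.

\bibitem{DES} J.~Dolbeault, M.~J.~Esteban and E.~S\'er\'e, \emph{On the eigenvalues of operators with gaps. Application to Dirac operators}, J. Funct. Anal. \textbf{174} (2000), 208--226.

\bibitem{Escobar} J.~F.~Escobar, \emph{Sharp constant in a Sobolev trace inequality}, Indiana Univ. Math. J. \textbf{37} (1988), 687--698.

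\bibitem{Folland} G.~B.~Folland, \emph{The tangential Cauchy--Riemann complex on spheres}, Trans. Amer. Math. Soc. \textbf{171} (1972), 83--133.

\bibitem{FL} R.~L.~Frank and E.~H.~Lieb, \emph{Sharp constants in several inequalities on the Heisenberg group}, Ann. of Math. \textbf{176} (2012), 349--381.

\bibitem{FrankLoss} R.~L.~Frank and M.~Loss, \emph{Which magnetic fields support a zero mode?}, J. Reine Angew. Math. \textbf{788} (2022), 1--36.

\bibitem{Henningsen} N.~Henningsen, \emph{Analytic torsion for symmetric contact manifolds}, arXiv:2609.13952.

\bibitem{Hijazi} O.~Hijazi, \emph{A conformal lower bound for the smallest eigenvalue of the Dirac operator and Killing spinors}, Comm. Math. Phys. \textbf{104} (1986), 151--162.

\bibitem{IT} A.~Ikeda and Y.~Taniguchi, \emph{Spectra and eigenforms of the Laplacian on $S^n$ and $P^n(\mathbb C)$}, Osaka J. Math. \textbf{15} (1978), 515--546.

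\bibitem{JL} D.~Jerison and J.~M.~Lee, \emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc. \textbf{1} (1988), 1--13.

\bibitem{JK} P.~Julg and G.~Kasparov, \emph{Operator $K$-theory for the group $SU(n,1)$}, J. Reine Angew. Math. \textbf{463} (1995), 99--152.

\bibitem{Kitaoka} A.~Kitaoka, \emph{Analytic torsions associated with the Rumin complex on contact spheres}, arXiv:1911.03092.

\bibitem{Kitaoka2} A.~Kitaoka, \emph{Ray--Singer torsion and the Rumin Laplacian on Sasakian manifolds}, arXiv:2612.43693.

\bibitem{Riviere} T.~Rivi\`ere, \emph{Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$}, Comm. Anal. Geom. \textbf{6} (1998), 427--483.

\bibitem{Rumin} M.~Rumin, \emph{Formes diff\'erentielles sur les vari\'et\'es de contact}, J. Differential Geom. \textbf{39} (1994), 281--330.

\bibitem{SW} E.~M.~Stein and G.~Weiss, \emph{Generalization of the Cauchy--Riemann equations and representations of the rotation group}, Amer. J. Math. \textbf{90} (1968), 163--196.

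\end{thebibliography}

\end{document}
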